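\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tp}{^{\mathsf t}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title[The Hurwitz problem determines the level]
{The Hurwitz sum-of-squares problem determines the level of the base field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11E25; Secondary 11E04, 11E88, 15A03}
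\keywords{sum-of-squares formulae; Hurwitz problem; level of a field; Clifford modules; base-field dependence}

\begin{abstract}
We prove that the types of the sum-of-squares formulae over a field determine its level. For each power of two $\ell$, we give types which occur over a field if and only if $-1$ is a sum of $\ell$ squares in it. We also find the asymptotic value of the least length $N_F(r,s)$ for $s$ slightly below a Hurwitz--Radon dimension: a nonreal field saves twice as many squares as a formally real one. Hence, for an absolute constant $c>0$ and every nonreal field $F$, one has $N_{\R}(r,s)-N_F(r,s)\geqslant s^c$ for infinitely many pairs $(r,s)$. These results extend a theorem of Zhang and Zhu on the type $[12,12,18]$.
\end{abstract}

\maketitle

\section{Introduction}

The existence of a sum-of-squares formula of a given type is now known to depend on the base field. This paper studies which arithmetic of the field is detected, and how large the dependence can be. All fields have characteristic different from $2$.

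\subsection{Hurwitz problem}

A triple $[r,s,n]$ is \emph{admissible} over a field $F$ if there are $F$-bilinear forms $z_\alpha(x,y)$ with
\[
 (x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=z_1^2+\cdots+z_n^2 .
\]
Such an identity is a \emph{formula of type} $[r,s,n]$, and $N_F(r,s)$ denotes the least possible $n$. The standard reference is Shapiro's book \cite{ShapiroBook}.

The case $s=n$ is the Hurwitz--Radon theorem, whose answer is the same over all fields. For $8\mid r$, it says that $[r,n,n]$ is admissible exactly when $2^{r/2-1}$ divides $n$. Formulae close to this range were studied by Lam and Yiu \cite{LamYiu}. Infinite families with integer coefficients were constructed by Yuzvinsky \cite{Yuzvinsky} and by Lenzhen, Morier-Genoud and Ovsienko \cite{LMO}.

\subsection{Dependence on the base field}

Shapiro conjectured that admissibility is independent of $F$; see \cite[Conjecture~14.22]{ShapiroBook}. Zhang and Zhu \cite{ZhangZhu} disproved this. They showed that $[12,12,18]$ is admissible when $-1$ is a square in $F$, and is not admissible when $F$ is formally real. Their example gives $N_{\R}(12,12)-N_{\C}(12,12)\geqslant3$. Its negative half is a theorem on real formulae, so it does not separate two nonreal fields.

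In another direction, Hrube\v{s} \cite{Hrubes} proved that $N_{\C}(n,n)=O(n^{1.62})$, and the exponent has been lowered to $\sqrt2+o(1)$ in \cite[Theorem~35]{RingCSP}. We know of no real lower bound that turns these results into a separation.

The \emph{level} $\ell(F)$ is the least number of squares in $F$ with sum $-1$. It is infinite when $F$ is formally real. By Pfister's theorem, the finite levels are exactly the powers of two \cite[Ch.~XI]{Lam}. Our first theorem shows that the Hurwitz problem distinguishes all of them.

\begin{theorem}\label{thm:level}
Let $a\geqslant4$ be an integer. For infinitely many integers $g$, the triple
\begin{equation}\label{eq:triple}
 [\,r,\ 2^r-t,\ 2^r-2a\,],\qquad r=2g(2a-3),\quad t=2ga(a-1),
\end{equation}
is admissible over a field $F$ if and only if $\ell(F)$ is finite and divides $a$. In particular, two fields with the same admissible triples have the same level.
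\end{theorem}

\begin{proof}
Take $g$ to be a sufficiently large multiple of the integer $g_1(a)$ in Proposition~\ref{prop:level-existence}. That proposition gives sufficiency, and Proposition~\ref{prop:level-nonexistence} gives necessity. For $a=5\cdot2^j$ the condition reads $\ell(F)\leqslant2^j$, which proves the last assertion.
\end{proof}

Our second theorem measures the dependence. Start from the Hurwitz--Radon type $[r,2^r,2^r]$ and remove $t$ of the $y$-variables. We determine asymptotically how many squares can then be saved. Put $\theta(F)=1$ if $F$ is formally real, and $\theta(F)=2$ otherwise.

\begin{theorem}\label{thm:asymptotic}
For every $\varepsilon>0$ there is $c>0$ with the following property. Let $F$ be a field, let $r$ be sufficiently large in terms of $F$ and $\varepsilon$, and let $r^{1/c}\leqslant t\leqslant2^{cr}$. Let $k$ be the least integer with $\binom{\lfloor r/2\rfloor}{k}\geqslant t$. Then
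\begin{equation}\label{eq:asymptotic}
 (\theta(F)-\varepsilon)\frac{2kt}{r}
 \leqslant 2^r-N_F(r,2^r-t)\leqslant
 (\theta(F)+\varepsilon)\frac{2kt}{r}.
\end{equation}
\end{theorem}

\begin{proof}
Combine Propositions~\ref{prop:saving} and~\ref{prop:no-more}.
\end{proof}

Taking $\varepsilon=1/4$ and $t=\lfloor2^{cr}\rfloor$, we obtain a gap which is exponential in $r$.

\begin{corollary}\label{cor:gap}
There is an absolute constant $c>0$ with the following property. If $F$ is formally real and $F'$ is not, then for every sufficiently large $r$ there is $s\in(2^{r-1},2^r)$ with
\[
 N_F(r,s)-N_{F'}(r,s)\geqslant s^c .
\]
\end{corollary}

\subsection{Consequences and outlook}

For $a=5$, the triples of Theorem~\ref{thm:level} are admissible precisely when $-1$ is a square. They are therefore admissible over $\mathbb F_5$ and $\mathbb F_9$ but not over $\mathbb F_3$, so Shapiro's conjecture fails even among finite fields of one characteristic. Corollary~\ref{cor:gap} shows that the gap between $\R$ and any nonreal field is unbounded, however large the level.

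Our constructions remove subspaces from a Clifford module. Over formally real fields we remove Hamming balls of coordinates, as in \cite{LMO}. Over nonreal fields the removed subspace of the target can have a large radical, and each dimension of the radical saves two squares.

The lower bounds come from a rigidity statement, Theorem~\ref{thm:rigidity}. In our range, every formula has the same Gram matrix as a restriction of a Hurwitz--Radon formula, once a few more $y$-variables are discarded. General formulae need not be such restrictions: J.~Zhu \cite{JZhu} proved this for the integral formula of type $[10,10,16]$.

Several questions are left open. The ratio $N_{\R}/N_{\C}$ tends to $1$ along our examples, and we do not know whether it is bounded in general. We do not separate two fields of the same level, such as $\Q$ and $\R$, or $\C$ and $\overline{\mathbb F}_p$. Our triples are large, and we do not decide whether $[12,12,18]$ itself is admissible over $\mathbb F_3$.

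\subsection{Organisation}

Section~\ref{sec:prelim} contains an existence criterion and two lemmas of linear algebra. The formulae are constructed in Section~\ref{sec:existence}. Section~\ref{sec:nonexistence} proves the rigidity theorem and deduces the nonexistence results.

\section{Clifford modules and pencils}\label{sec:prelim}

Let $(V,q)$ be a nondegenerate quadratic space of dimension $r=2m$, and put $d=2^{m-1}$. In the Clifford algebra $\Cl(V)$ we have $x^2=q(x)$ for $x\in V$. We write $u\mapsto u^*$ for the anti-involution fixing $V$. A \emph{Clifford module} is a finite-dimensional $\Z/2$-graded module $M=M_0\oplus M_1$ over $\Cl(V)$.

Suppose that $V=W\oplus W^\vee$ is hyperbolic. Then $V$ acts on $\Delta=\bigwedge W$ by exterior multiplication and contraction. Every Clifford module is a direct sum of copies of $\Delta$, each with one of its two gradings \cite{Chevalley}. By extension of scalars, $d$ divides $\dim M_0$ for every $V$ and $M$.

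\subsection{An existence criterion}

A symmetric bilinear form $\beta$ on $M$, possibly degenerate, is \emph{invariant} if $M_0\perp M_1$ and $\beta(xu,u')=\beta(u,xu')$ for $x\in V$. For a subspace $U\subset M$ put
\[
 \|U\|=\dim U+\dim\rad U=2\dim U-\rk(\beta|_U).
\]
We call $U$ \emph{balanced} if $U/\rad U$ is hyperbolic. Recall that a sum of $n\geqslant1$ squares is a hyperbolic form if and only if $2\ell(F)$ is finite and divides $n$ \cite[Ch.~XI]{Lam}.

\begin{proposition}\label{prop:criterion}
Let $V$ be hyperbolic, and let $M$ be a Clifford module with an invariant form. Let $U\subset M_0$ and $Z\subset M_1$ be balanced subspaces with $VU\subset Z$, and let $n_0\geqslant2\dim M_0$ be a multiple of $2d$. If $2\ell(F)$ divides $r$, $n_0$, $\|U\|$ and $\|Z\|$, then $[r,n_0-\|Z\|,n_0-\|U\|]$ is admissible over $F$.
\end{proposition}

\begin{proof}
Add copies of $\Delta$ with the zero form until $\dim M_0=n_0/2$. Then replace $M$ by $M\oplus M^\vee$, with the invariant form $\beta(u,u')+\lambda(u')+\lambda'(u)$. Now $M_0$ and $M_1$ are hyperbolic of dimension $n_0$.

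Let $S$ be a complement of the radical in $Z^\perp\subset M_1$, and let $N$ be the quotient of $U^\perp\subset M_0$ by its radical. By invariance $VS\subset U^\perp$, and $\beta(xy,xy)=q(x)\beta(y,y)$. So we have a composition $V\times S\to N$. The spaces $S$ and $N$ have dimensions $n_0-\|Z\|$ and $n_0-\|U\|$. They are hyperbolic, because their Witt classes are the negatives of those of $Z/\rad Z$ and $U/\rad U$. By the divisibility assumption, the forms on $V$, $S$ and $N$ are sums of squares.
\end{proof}

\subsection{Pencils}

A \emph{pencil} $A\colon S\to N$ is a family of linear maps $A(x)\colon S\to N$ depending linearly on $x\in V$. For $q=\sum x_i^2$, a formula of type $[r,s,n]$ is a pencil $F^s\to F^n$ with $A(x)\tp A(x)=q(x)I$.

Let $Q$ be the cone $q=0$, which is irreducible for $r\geqslant3$. We write $\rk A$ and $\rk_QA$ for the largest ranks of $A(x)$ on $V$ and on $Q$, over the algebraic closure $\overline F$. Part~(a) of the next lemma is the classical argument of Flanders \cite{Flanders}.

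\begin{lemma}\label{lem:flanders}
\begin{enumerate}
\item[(a)] If $A(x)$ has rank $\rk A$, then $A(V)\ker A(x)\subset\im A(x)$. If $0\ne w\in Q$ and $A(w)$ has rank $\rk_QA$, then $A(w^\perp)\ker A(w)\subset\im A(w)$.
\item[(b)] Let $R$ be a matrix of quadratic forms which has rank at most $e$ on $Q$, and let $q(x_0)=1$. Then $R(x)-q(x)R(x_0)$ has rank at most $2e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose bases in which the given map is $\left(\begin{smallmatrix}I&0\\0&0\end{smallmatrix}\right)$. The minors bordering $I$ vanish on $V$, respectively on $Q$. Their derivatives along a tangent vector $v$ are the entries of the lower right block of $A(v)$, so this block is zero.

(b) For generic $x$, the plane through $x$ and $x_0$ has a basis $w,w'$ with $q(uw+u'w')=uu'$. On this plane $R/q$ is a constant matrix plus $(u/u')R(w)+(u'/u)R(w')$.
\end{proof}

\subsection{Expansion}

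Let $V'$ be a nondegenerate quadratic space of dimension $r-2$ over $\overline F$. Define $h(T)$ to be the largest dimension of a subspace $U\subset M_0$ with $\dim V'U\leqslant T$, as $M$ runs over the Clifford modules for $V'$. For $2k+2<m$ put
\[
 \eta_k=\frac{k+1}{m-2k-2}.
\]

\begin{lemma}\label{lem:expansion}
\begin{enumerate}
\item[(a)] If $T<(a+1)(m-1-a)$, then $h(T)\leqslant a$.
\item[(b)] If $T\leqslant\binom{m-1}{k}$, then $h(T)\leqslant\eta_kT$.
\item[(c)] Let $M$ be a Clifford module for $V$ over $\overline F$, and let $Z$ be a subspace of $M_0$ or of $M_1$. For generic $w\in Q$ one has $\dim(Z\cap\ker w)\leqslant h(\dim Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Clifford module for $V'$ has a basis of exterior monomials $e_{I,\alpha}$, where $I\subset\{1,\ldots,m-1\}$ and $\alpha$ numbers the summands. We regard these as the vertices of disjoint $(m-1)$-dimensional cubes, and order them by the weight $2^m\alpha+\sum_{i\in I}2^i$.

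Multiplication by $e_i$ and the dual contraction each shift weights by a constant. So if $u$ has leading monomial $e_{I,\alpha}$, one of these two operators produces a vector with leading monomial $e_{I\triangle\{i\},\alpha}$. Let $X$ be the set of leading monomials of $U$. Then $|X|=\dim U$, and $\dim V'U$ is at least the number of neighbours of $X$.

Two vertices have at most two common neighbours. Hence $a+1$ vertices have at least $(a+1)(m-1-a)$ neighbours, which gives (a).

For (b), note that $|X|\leqslant T$, since an anisotropic vector acts injectively. Harper's theorem \cite{Harper} states that, among sets of vertices of a cube of a given size, an initial segment of the simplicial order has the smallest closed neighbourhood. This order lists the subsets $I$ by size, and then lexicographically. A segment $Y$ with $|Y|\leqslant\binom{m-1}{k}$ contains only subsets with $|I|\leqslant k$. Counting the edges leading upwards from $Y$ shows that its closed neighbourhood has at least $|Y|(m-1-k)/(k+1)$ elements. Apply this to the part of $X$ in each cube and subtract $|X|$. We find that $X$ has at least $|X|/\eta_k$ neighbours.

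For (c), choose $V'\subset w^\perp$. Lemma~\ref{lem:flanders}(a), applied to the action on $Z$, gives $V'(Z\cap\ker w)\subset wZ$.
\end{proof}

\section{The separating types}\label{sec:existence}

\subsection{Removing a totally isotropic subspace}

\begin{lemma}\label{lem:configuration}
Let $a\geqslant4$, and let $V_0$ be a split quadratic space of dimension $2a-3$ over a field with sufficiently many elements in terms of $a$. Then $V_0$ has maximal totally isotropic subspaces $W_1,\ldots,W_a$ such that the spaces $L_{ij}=(W_i+W_j)^\perp$, $i\ne j$, are anisotropic lines, and
\begin{equation}\label{eq:configuration}
 W_i^\perp=\bigoplus_{j\ne i}L_{ij}\qquad(1\leqslant i\leqslant a).
\end{equation}
\end{lemma}

\begin{proof}
First suppose that the field is algebraically closed. The tuples $(W_i)$ form an irreducible variety and the conditions are open, so it suffices to satisfy them for one index $i$ at a time. Fix $W_i$. The space $W_i^\perp$ has dimension $a-1$ and is a direct sum of anisotropic lines $L_j$, $j\ne i$. Each $L_j^\perp$ is hyperbolic and contains $W_i$ as a Lagrangian. Take for $W_j$ a complementary Lagrangian; then $L_{ij}=L_j$.

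The variety of tuples has an open cell which is an affine space over $\Z[1/2]$. In this cell the bad tuples are the common zeros of finitely many polynomials depending only on $a$. By the first paragraph, in each characteristic one of these polynomials is nonzero. It takes a nonzero value over any field with more elements than its degree.
\end{proof}

\begin{proposition}\label{prop:level-existence}
For $a\geqslant4$ there is an integer $g_1(a)$ such that, whenever $g_1(a)\mid g$ and $\ell(F)\mid a$, the triple \eqref{eq:triple} is admissible over $F$.
\end{proposition}

\begin{proof}
Choose $g_0$ so that Lemma~\ref{lem:configuration} applies to fields with at least $3^{g_0}$ elements, and put $g_1=4ag_0$. Let $F'$ be the extension of $F$ of degree $g_0$ if $F$ is finite, and let $F'=F$ otherwise. Tensor a configuration over $F'$ with a hyperbolic $F'$-space of $F$-dimension $2g$, and compose the form with the trace to $F$. We obtain a hyperbolic $F$-space $V$ of dimension $r$ with totally isotropic subspaces $W_i$ of dimension $2g(a-2)$. The spaces $L_{ij}=(W_i+W_j)^\perp$ are nondegenerate of dimension $2g$, and \eqref{eq:configuration} holds. Let $p_{ij}$ be the orthogonal projection onto $L_{ij}$.

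Put $M=\bigoplus_i\Cl(V)/\Cl(V)W_i$, and let $\psi_i\in M_0$ be the class of $1$ in the $i$th summand. Since $V=W_i\oplus L_{ij}\oplus W_j$, an ordered monomial basis of $\Cl(V)$ gives an isomorphism of vector spaces
\[
 \Cl(V)\big/\bigl(W_i\Cl(V)+\Cl(V)W_j\bigr)\cong\Cl(L_{ij}).
\]
For $i<j$, choose a nondegenerate alternating form $\omega_{ij}$ on $L_{ij}$. Choose a functional $\lambda_{ij}$ on this quotient which vanishes on $1$ and on the odd part, and satisfies $\lambda_{ij}(xy)=\omega_{ij}(x,y)$ for $x,y\in L_{ij}$. Set $\lambda_{ji}(u)=\lambda_{ij}(u^*)$ and $\lambda_{ii}=0$. Then
\[
 \beta(u\psi_i,u'\psi_j)=\lambda_{ij}(u^*u')
\]
is an invariant form on $M$. The span $U$ of the $\psi_i$ is totally isotropic, so $\|U\|=2a$.

Now let $Z=VU=\bigoplus_iV/W_i$. For $i<j$, the form $\lambda_{ij}(xy)$ on $V$ is alternating because $\lambda_{ij}(1)=0$. Its radical contains $W_i$ and $W_j$, so
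\[
 \beta(x\psi_i,y\psi_j)=\omega_{ij}(p_{ij}x,p_{ij}y).
\]
By \eqref{eq:configuration}, the projections identify $V/W_i$ with $\bigoplus_{j\ne i}L_{ij}$. Hence $Z$ is the orthogonal sum, over $i<j$, of hyperbolic spaces $L_{ij}\oplus L_{ij}$, and $\|Z\|=2ga(a-1)=t$. Finally $2\dim M_0=a2^{r-2g(a-2)}\leqslant2^r$, so Proposition~\ref{prop:criterion} applies with $n_0=2^r$.
\end{proof}

\subsection{Removing Hamming balls}

Let $m$ be even, and put
\[
 \Delta_j=\textstyle\bigwedge^jW\oplus\bigwedge^{j-2}W\oplus\cdots,\qquad D_j=\dim\Delta_j .
\]
Then $V\Delta_j\subset\Delta_{j+1}$. We always grade $\Delta$ so that $\Delta_j$ is even.

\begin{lemma}\label{lem:block}
Let $V$ be hyperbolic, let $j+1\leqslant m/2$, and suppose that $|F|\geqslant2L$. There is a Clifford module $M$ with an invariant form and $\dim M_0=2Ld$, which has balanced subspaces $U\subset M_0$ and $Z\subset M_1$ such that $VU\subset Z$ and
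\[
 \|U\|\geqslant(4L-2)\binom mj,\qquad
 \|Z\|\leqslant2L\binom m{j+1}+6LD_{j-1}.
\]
\end{lemma}

\begin{proof}
Let $\langle\alpha,\alpha'\rangle$ be the coefficient of $e_1\cdots e_m$ in $\alpha^*\wedge\alpha'$. This is Chevalley's pairing on $\Delta$, and $\langle x\alpha,\alpha'\rangle=\langle\alpha,x\alpha'\rangle$ for $x\in V$. The elements $E_\tau=\prod_i(1+\tau e_{2i-1}e_{2i})$ normalise $V$. For $\alpha,\alpha'$ of degrees $i,i'$ of the same parity,
\begin{equation}\label{eq:scaling}
 \langle E_\tau\alpha,E_\sigma\alpha'\rangle
 =\langle\alpha,E_{\sigma-\tau}\alpha'\rangle
 =(\sigma-\tau)^{(m-i-i')/2}\langle\alpha,E_1\alpha'\rangle .
\end{equation}

The pairing between $\Delta_{j+1}$ and $E_1\Delta_{j+1}$ is perfect. Indeed, the annihilators in $V$ of the spinors $E_1$ and $1$ are complementary Lagrangians; let $(u_i)$ and $(v_i)$ be dual bases of them. The two spaces have bases $u_I\cdot1$ and $v_I\cdot E_1$, with $|I|=j+1,j-1,\ldots$, and $\langle u_I\cdot1,v_J\cdot E_1\rangle=\pm\delta_{IJ}$. It follows that the form $\langle\alpha,E_1\alpha'\rangle$ on $\bigwedge^{j+1}W$ has corank at most $D_{j-1}$.

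Choose distinct elements $\tau_1,\ldots,\tau_L,\sigma_1,\ldots,\sigma_L\in F$, and let $M=\Delta^L\oplus\Delta^L$. Let $\beta$ be the symmetric form which vanishes on both halves, and which pairs the $p$th copy in the first half with the $p'$th copy in the second by $(\sigma_{p'}-\tau_p)^{j-m/2}\langle\ ,\ \rangle$. Put
\[
 U=\bigoplus_pE_{\tau_p}\Delta_j\oplus\bigoplus_{p'}E_{\sigma_{p'}}\Delta_j ,
\]
and define $Z$ in the same way with $\Delta_{j+1}$. Then $VU\subset Z$. Both spaces are balanced, being sums of two totally isotropic halves.

By \eqref{eq:scaling}, the block of bidegree $(i,i')$ in the pairing between the halves is the tensor product of $\langle\alpha,E_1\alpha'\rangle$ with the matrix
\[
 \bigl((\sigma_{p'}-\tau_p)^{\,j-(i+i')/2}\bigr)_{p,p'} .
\]
For $i=i'=j$ this matrix has rank one. For $i=i'=j+1$ it is a Cauchy matrix, hence invertible. Therefore
\[
 \rk(\beta|_U)\leqslant2\binom mj+4LD_{j-2},\qquad
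 \rk(\beta|_Z)\geqslant2L\left(\binom m{j+1}-D_{j-1}\right).
\]
Since $\dim U=2LD_j$ and $\dim Z=2LD_{j+1}$, the stated bounds follow.
\end{proof}

\begin{proposition}\label{prop:saving}
In Theorem~\ref{thm:asymptotic}, the first inequality of \eqref{eq:asymptotic} holds for all sufficiently small $c$.
\end{proposition}

\begin{proof}
Put $m=\lfloor r/2\rfloor$ and $n_0=2^r$. The bounds on $t$ give $1/c\leqslant k\leqslant cr+1$, so $k$ is large and $k/m$ is small. Fix an integer $L$, large in terms of $\varepsilon$, and put $j=\lfloor(1-1/L)k\rfloor$. We have $\binom m{k-1}<t\leqslant((m-k)/k)^{2k}$. Hence, for small $c$,
\begin{equation}\label{eq:small-block}
 \binom m{j+1}\leqslant t\left(\frac k{m-k}\right)^{k/L-2}\leqslant t^{1-1/(4L)}\leqslant\frac t{r^2}.
\end{equation}
Also $D_{j-1}=O(k^2/m^2)\binom m{j+1}$. We may set $x$-variables equal to zero, so we may increase $r$ by a bounded amount while keeping $n_0$, $t$ and $j$ fixed. This changes $\binom m{j+1}$ by a bounded factor. Thus we assume that $8\mid r$, and that $2\ell(F)\mid r$ if $F$ is nonreal.

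Let $F$ be nonreal. Apply Lemma~\ref{lem:block}. If $F$ is too small, apply it over an extension of degree at most $L$ and compose the form with the trace; this multiplies all dimensions and ranks by the degree. Take the largest number of copies which is divisible by $r$ and for which the bound on the total $\|Z\|$ is at most $t$. By \eqref{eq:small-block}, this bound is then $(1-O(1/r))t$. The total $\|U\|$ is therefore at least
\[
 \left(2-\frac1L\right)\frac{j+1}{m}\left(1-O\Bigl(\frac{k^2}{m^2}\Bigr)-O\Bigl(\frac1r\Bigr)\right)t ,
\]
where only the last implied constant depends on $F$ and $L$. The total $\dim M_0$ is $O(td)$, which is less than $n_0/2$. Proposition~\ref{prop:criterion} gives the claim.

For formally real $F$ we use the construction of \cite{LMO}, written in terms of spinors. Regard $\bigwedge\Q(\sqrt{-1})^m$ as a $\Q$-space with orthonormal basis $e_I,\sqrt{-1}\,e_I$. Let $\iota_p$ be the contraction dual to $e_p$. The operators $e_p+\iota_p$ and $\sqrt{-1}(e_p-\iota_p)$ are $r$ anticommuting symmetric involutions. They map the coordinate subspace $\Delta_{j+1}^\perp$ of the odd part into the coordinate subspace $\Delta_j^\perp$ of the even part. This gives a formula over $\Q$ of type $[r,2d-2D_{j+1},2d-2D_j]$. Take the direct sum of $\lfloor t/(2D_{j+1})\rfloor$ copies of it and the appropriate number of formulae of type $[r,2d,2d]$. The same estimates apply, with $1$ in place of $2-1/L$.
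\end{proof}

\section{Nonexistence}\label{sec:nonexistence}

\subsection{A rough approximation}

In this subsection the field is algebraically closed and all implied constants are absolute. Let $A\colon S\to N$ be a pencil, with $s=\dim S$ and $n=\dim N$. We call $A$ \emph{split} if $BA=qI$ for some pencil $B$; its \emph{excess} is then $n-s$. A split pencil of excess zero is a \emph{Clifford pencil}. It defines a Clifford module, so its size is a multiple of $d$.

The \emph{defect} $\df A$ is the least $e$ for which there are a Clifford pencil $C$, of size within $e$ of both $s$ and $n$, and constant matrices $P,R$ with $\rk(PAR-C)\leqslant e$. The defect is invariant under transposition and changes of basis. It changes by $O(e)$ if we delete at most $e$ rows and columns, or add a pencil of rank at most $e$.

The following reduction is an approximate form of Kn\"orrer periodicity \cite{Knorrer}. Let $w,w'\in Q$ satisfy $q(uw+u'w')=uu'$, and let $V'=\langle w,w'\rangle^\perp$. Suppose that $A(w)$ has rank $f=\rk_QA$. By Lemma~\ref{lem:flanders}(a), the restriction of $A$ to $V'$ is block triangular, with diagonal blocks
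\[
 A_+\colon\ker A(w)\to\im A(w),\qquad A_-\colon S/\ker A(w)\to N/\im A(w).
\]
Let $p$ be the rank of the map $\ker A(w)\to N/\im A(w)$ induced by $A(w')$.

\begin{lemma}\label{lem:reduction}
In suitable bases, $A_+$ has an $f\times p$ submatrix $A_*$ and $A_-$ has a $p\times f$ submatrix $B_*$ with $B_*A_*=-qI$. If $s-f-p$, $n-f-p$ and $f-p$ are at most $e$, then
\[
 \df A=O(e+\df A')\qquad\text{for each }A'\in\{A_+,A_-,A_*,B_*\}.
\]
\end{lemma}

\begin{proof}
Choose bases in which $A(w)=\left(\begin{smallmatrix}0&I_f\\0&0\end{smallmatrix}\right)$. Delete $s-f-p$ columns and $n-f-p$ rows so that the lower left block of $A(w')$ becomes $I_p$. Use this block to clear the diagonal blocks of $A(w')$. The resulting pencil, at $uw+u'w'+v$ with $v\in V'$, is
\[
 \begin{pmatrix}A_*(v)&uI_f+G(v)+u'H\\u'I_p&B_*(v)\end{pmatrix},
\]
where $G$ is linear and $H$ is constant. It has rank at most $f$ when $u=1$ and $u'=-q(v)$. The Schur complement therefore vanishes:
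\[
 -q(v)I_p=B_*(v)\bigl(I+G(v)-q(v)H\bigr)^{-1}A_*(v).
\]
Comparing terms of degrees $2$, $3$ and $4$ in $v$ gives
\[
 B_*A_*=-qI,\qquad B_*GA_*=0,\qquad B_*(G^2+qH)A_*=0 .
\]
Thus $G$ and $G^2+qH$ have rank at most $2(f-p)$, and $H$ has rank at most $4(f-p)$. It remains to bound the defect of $K=\left(\begin{smallmatrix}A_*&uI\\u'I&B_*\end{smallmatrix}\right)$. By transposition, and since at most $e$ rows or columns were deleted from $A_\pm$, we may take $A'=A_*$.

Write $\approx$ for equality up to rank $O(e+\df A_*)$. Let $PA_*R\approx C$, where $C$ is a Clifford pencil on $V'$ with $C'C=qI$. The matrices $P,R$ have nearly full rank, so there are constant $P',R'$ with $PP'$, $P'P$, $RR'$, $R'R$ all $\approx I$. Then $R'B_*P'C\approx-qI$, whence $R'B_*P'\approx-C'$. Consequently
\[
 \begin{pmatrix}P&0\\0&R'\end{pmatrix}K\begin{pmatrix}R&0\\0&P'\end{pmatrix}
 \approx\begin{pmatrix}C&uI\\u'I&-C'\end{pmatrix}.
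\]
The last matrix is a Clifford pencil on $V$, as its product with $\left(\begin{smallmatrix}C'&uI\\u'I&-C\end{smallmatrix}\right)$ is $(uu'+q(v))I$.
\end{proof}

\begin{proposition}\label{prop:rough}
There is an absolute constant $\kappa\geqslant1$ with the following property. If $t\geqslant2$ and $r\geqslant\kappa\log_2t$, then every split pencil of excess at most $t$ has defect at most $t^\kappa$.
\end{proposition}

\begin{proof}
For any pencil put $\delta(A)=2\rk_QA-\rk A$. We shall reduce $\delta$ by a constant factor at the cost of at most four variables.

\emph{Step 1: square pencils.} Let $Y$ be a generically invertible pencil of size $b$, and let $f=\rk_QY$. Choose $w,w'$ generically, and put $j=b-f-p$. The binary form $\det Y(uw+u'w')$ has degree $b$, and it vanishes at $w$ to order at least $b-f+j$. Indeed, after $u'$ is factored out of the $b-f$ columns belonging to $\ker Y(w)$, the remaining matrix has corank $j$ at $w$. The same holds at $w'$ with its own value of $j$, and we may assume that the value at $w$ is the smaller one. Then $2(b-f+j)\leqslant b$, so
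\[
 0\leqslant j\leqslant\tfrac12\delta(Y),\qquad f-p=\delta(Y)+j\leqslant\tfrac32\delta(Y).
\]
Passing to a maximal generically invertible submatrix, we see that $\delta\geqslant0$ for every pencil.

Apply Lemma~\ref{lem:reduction} to $Y$. On the cone in $V'$ we have $B_*A_*=0$, so $\rk_QA_*+\rk_QB_*\leqslant f$. Hence $\delta(A_*)+\delta(B_*\tp)\leqslant2(f-p)$. One of these two pencils is therefore a split pencil $Y'$ whose excess and $\delta$ are at most $\frac32\delta(Y)$, and $\df Y=O(\delta(Y)+\df Y')$.

\emph{Step 2: split pencils.} Let $BA=qI$, and put $\delta=\delta(A)=2f-s$. For $y\in\ker A(w)$ we have $B(w)A(w')y=y$, while $B(w)A(w)=0$. Hence $p=s-f$, and $A_+$ is split of excess $\delta$.

We claim that $\rk A_-\geqslant s/2$. Take an anisotropic $v\in V'$, and put $T=B(v)A(w)=-B(w)A(v)$. Suppose that $A(v)y\in\im A(w)$. Applying $B(v)$ gives $y\in\im T$, and applying $B(w)$ gives $y\in\ker T$. Since $\dim(\im T\cap\ker T)\leqslant s/2$, the claim follows. In particular $n-f\geqslant s/2$, that is, $\delta\leqslant2(n-s)$.

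Block triangularity gives $\rk_QA_++\rk_QA_-\leqslant f$. Therefore
\[
 \delta(A_+)+\delta(A_-)\leqslant2f-(s-f)-\tfrac12s=\tfrac32\delta .
\]
If $\delta(A_+)\leqslant\frac9{10}\delta$, put $A'=A_+$. Otherwise $\delta(A_-)\leqslant\frac35\delta$. In that case let $Y$ be a maximal generically invertible submatrix of $A_-$. It omits at most $\delta/2$ columns and $n-s$ rows, and $\delta(Y)\leqslant\delta(A_-)$. Let $A'$ be the pencil $Y'$ of Step~1. In both cases $A'$ is split of excess at most $\delta$, and
\[
 \delta(A')\leqslant\tfrac9{10}\delta,\qquad \df A=O(n-s+\df A').
\]

\emph{Step 3: iteration.} Initially $\delta\leqslant2t$. After $O(\log t)$ applications of Step~2 we have $\delta=0$, and one further application gives a Clifford pencil, of defect zero. For large $\kappa$, at least four variables remain throughout. All excesses are at most $2t$, so $\df A\leqslant t^{O(1)}$.
\end{proof}

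\subsection{Rigidity}

From now on $q=\sum x_i^2$, and $\mathbf e_1,\ldots,\mathbf e_r$ is the standard basis of $V$. Fix a sufficiently small absolute constant $c_0>0$. We assume that $r=2m$ exceeds a suitable absolute constant, and that
\begin{equation}\label{eq:range}
 8\mid r,\qquad d\mid n_0,\qquad 1\leqslant k\leqslant c_0m,\qquad 2\leqslant t\leqslant\tfrac12\binom{m-1}{k}.
\end{equation}

\begin{theorem}\label{thm:rigidity}
Assume \eqref{eq:range}, and let $F$ be $\R$ or algebraically closed. Let $A\colon S\to N$ be a formula of type $[r,n_0-t,n_0]$ over $F$, and identify $S$ with a subspace of $N$ by $A(\mathbf e_1)$. Then there are a formula $\gamma\colon N\to N$ of type $[r,n_0,n_0]$ and a subspace $S_1\subset S$ of codimension at most $24\eta_kt$ such that
\begin{equation}\label{eq:gram}
 A(x)y\cdot A(x')y'=\gamma(x)y\cdot\gamma(x')y'\qquad(x,x'\in V,\ y,y'\in S_1).
\end{equation}
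\end{theorem}

\begin{proof}
Among the formulae $\gamma\colon N\to N$ over $F$ with $\gamma(\mathbf e_1)=I$, choose one which minimises
\[
 e=\rk(A-\gamma|_S).
\]

\emph{Step 1: $e=O(rt^\kappa)$.} As $c_0$ is small, every quantity of order $rt^\kappa$ below is less than $d$. Write $\approx$ for equality up to rank $O(t^\kappa)$. Proposition~\ref{prop:rough} gives $PAR\approx C$ over $\overline F$. The size of $C$ is a multiple of $d$ within $t^\kappa$ of $n_0$, so it equals $n_0$. Altering $P$ and $R$ by rank $O(t^\kappa)$, we make $P$ invertible and $R$ surjective. If $\varphi$ is a section of $R$, then $PA\approx C\varphi$.

When $F=\R$, we may take $C$ real, because the even Clifford algebra is split for $8\mid r$. We then replace $P$ and $\varphi$ by the real parts of $\lambda P$ and $\lambda\varphi$, with $\lambda\in\C$ chosen to keep the first invertible.

In either case $J(x)=P^{-1}C(x)C(\mathbf e_1)^{-1}P$ is a Clifford pencil over $F$, with $J(\mathbf e_1)=I$ and $A\approx J|_S$. The operators $J_i=J(\mathbf e_i)$, $i\geqslant2$, anticommute and have square $-I$. Every module for these relations has dimension divisible by $d$. Since $A(\mathbf e_i)$ is an isometry, $J_i\tp J_i\approx I$. The $J_i$ generate a finite group $\mathcal G$, whose elements are signed products of fewer than $r$ generators. So $\rk(g\tp g-I)\leqslant e_1$ for all $g\in\mathcal G$, where $e_1=O(rt^\kappa)$.

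We next find a $\mathcal G$-invariant form close to the dot product. We pass to graphs, as in \cite{KP}, and use a standard submodularity argument (compare \cite{BeckLecouvey}). Let $\mathcal G$ act on $N\oplus N$ by $(g,(g\tp)^{-1})$, and let $\Lambda$ be the diagonal. For subspaces put
\[
 \dist(X,Y)=\dim X+\dim Y-2\dim(X\cap Y),
\]
and let $\Phi(X)$ be the average of $\dist(X,g\Lambda)$ over $\mathcal G$. Then $\Phi(X+Y)+\Phi(X\cap Y)\leqslant\Phi(X)+\Phi(Y)$. Hence $\Phi$ has a largest minimiser $X_0$, which is $\mathcal G$-invariant, and
\[
 \dist(X_0,\Lambda)=\Phi(X_0)\leqslant\Phi(\Lambda)\leqslant2e_1 .
\]
The kernel and cokernel of the first projection $X_0\to N$ are modules of dimension less than $d$, so they vanish. Thus $X_0$ is the graph of a matrix. Its symmetric part $\Sigma$ satisfies $g\tp\Sigma g=\Sigma$ and $\rk(\Sigma-I)=O(e_1)$.

The radical of $\Sigma$ is invariant and has dimension less than $d$, so it is zero. Over $\R$, the same applies to the sum of the negative eigenspaces of $\Sigma$ relative to an invariant Euclidean form, so $\Sigma$ is positive definite. Hence $\Sigma$ is isometric to the dot product. The two forms agree on a nondegenerate subspace of codimension $O(e_1)$. By Witt's theorem there is an isometry $\chi$ from $\Sigma$ to the dot product with $\rk(\chi-I)=O(e_1)$. The operators $\chi J_i\chi^{-1}$ are orthogonal with square $-I$, hence skew-symmetric. So $\chi J\chi^{-1}$ is a formula, and $e=O(e_1)$.

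\emph{Step 2: \eqref{eq:gram} holds on a subspace of codimension at most $2e$.} Give $N\oplus N$ the form $z_1\cdot z_1'-z_2\cdot z_2'$, and put $\widehat A(x)y=(A(x)y,\gamma(x)y)$. The diagonal $\Lambda$ and each space $\widehat A(x)S$ are totally isotropic.

Apply Lemma~\ref{lem:flanders}(a) to $A-\gamma|_S$. We obtain $S_0\subset S$ of codimension $e$ such that $\widehat A(V)S_0$ lies in a space $X\supset\Lambda$ with $\dim X/\Lambda\leqslant e$. Then $\dim(X/\rad X)\leqslant2e$. The induced pencil $S_0\to X/\rad X$ has totally isotropic images, so its rank is at most $e$. A second application of the lemma gives $S_1\subset S_0$ of codimension at most $e$ whose images all lie in one of these totally isotropic spaces. Thus the span $\Gamma$ of $\widehat A(V)S_1$ is totally isotropic, which is \eqref{eq:gram}.

\emph{Step 3: improving the bound on $e$.} The pencils $\gamma$ and $\gamma\tp$ define a Clifford module. Put $h=h(t+2e)$, and form the orthogonal complements
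\[
 Z=S_1^\perp,\qquad U=(\gamma(V)S_1)^\perp
\]
in $N$. Then $\dim Z\leqslant t+2e$ and $\gamma(V)\tp U\subset Z$. For generic $w\in Q$, the space $\ker\gamma(w)=\im\gamma(w)\tp$ is its own orthogonal complement. So the codimension of $\gamma(w)S_1$ in $\im\gamma(w)$ is $\dim(Z\cap\ker\gamma(w))$. The definition of $h$ and Lemma~\ref{lem:expansion}(c) give
\begin{equation}\label{eq:two-bounds}
 \dim U\leqslant h,\qquad \dim\gamma(w)S_1\geqslant\tfrac12n_0-h .
\end{equation}

The two projections of $\Gamma$ pull the dot product back to the same form, whose rank is at least $n_0-2\dim U$. As $\dim\Gamma\leqslant n_0$, this form is nondegenerate on a subspace $\Gamma'$ of codimension at most $2h$. By Witt's theorem there is an isometry $\psi$ of $N$ with $z_1=\psi z_2$ for $(z_1,z_2)\in\Gamma'$. Hence $A-\psi\gamma$ has rank at most $2h$ on $S_1$. By \eqref{eq:two-bounds},
\[
 \dim\bigl(\im A(w)\cap\im\psi\gamma(w)\bigr)\geqslant\tfrac12n_0-3h .
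\]
The space $\im A(w)$ is totally isotropic, so its dimension is at most $n_0/2$. It follows that $\gamma(x)\tp\psi\tp A(x)$ has rank at most $3h$ on $Q$. Apply Lemma~\ref{lem:flanders}(b) with $x_0=\mathbf e_1$, and multiply on the left by $\psi\gamma(x)/q(x)$. This shows that $A-\psi\gamma\psi^{-1}|_S$ has rank at most $6h$. By the minimality of $e$,
\[
 e\leqslant6h(t+2e).
\]

Put $k_1=\lfloor m/30\rfloor$, so that $\eta_{k_1}\leqslant1/24$. Since $c_0$ is small, Step~1 gives $t+2e\leqslant\binom{m-1}{k_1}$. Lemma~\ref{lem:expansion}(b) now yields $e\leqslant(t+2e)/4$, that is, $t+2e\leqslant2t$. We may therefore apply the same lemma with $k$, and obtain $e\leqslant12\eta_kt$.
\end{proof}

\subsection{The lower bounds}

\begin{corollary}\label{cor:lower}
Assume \eqref{eq:range}, and put $T=(1+24\eta_k)t$. Let $A$ be a formula of type $[r,n_0-t,n]$ over any field $F$, with $n\leqslant n_0$. Then
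\[
 n\geqslant n_0-\theta(F)h(T),\qquad \rk_QA\geqslant\tfrac12n_0-h(T)-h(h(T)).
\]
\end{corollary}

\begin{proof}
Append $n_0-n$ zero forms and apply Theorem~\ref{thm:rigidity} over $\overline F$. We keep the notation of its proof, so \eqref{eq:two-bounds} holds with $h(T)$ in place of $h$. By \eqref{eq:gram}, the dot product has the same rank on $A(V)S_1$ as on $U^\perp$. Thus $n\geqslant n_0-2\dim U$.

If $F$ is formally real, the type is admissible over a real closure of $F$, and hence over $\R$ by Tarski's principle. Over $\R$ the space $U^\perp$ is nondegenerate, and we obtain $n\geqslant n_0-\dim U$.

Finally, let $w\in Q$ be generic. If $y\in S_1$ and $A(w)y=0$, then $\gamma(w)y\in U\cap\ker\gamma(w)\tp$ by \eqref{eq:gram}. This space has dimension at most $h(h(T))$ by Lemma~\ref{lem:expansion}(c). The bound on $\rk_QA$ follows from \eqref{eq:two-bounds}.
\end{proof}

\begin{proposition}\label{prop:level-nonexistence}
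Let $a\geqslant4$, and let $g$ be a multiple of $4$ which is sufficiently large in terms of $a$. If the triple \eqref{eq:triple} is admissible over $F$, then $\ell(F)$ is finite and divides $a$.
\end{proposition}

\begin{proof}
Here $m=g(2a-3)$ and $t=(a+1)m-g(a-3)$. Apply Corollary~\ref{cor:lower} with $n_0=2^r$ and $k=2$. The difference $T-t$ is bounded in terms of $a$, so $T<(a+1)(m-1-a)$ for large $g$. Lemma~\ref{lem:expansion}(a) gives $h(T)\leqslant a$ and $h(h(T))=0$. Hence $\rk_QA\geqslant n/2$, where $n=2^r-2a$.

Let $K$ be the function field of $Q$ over $F$, and let $w\in K^r$ be the generic point. Then $\im A(w)\subset K^n$ is totally isotropic of dimension $n/2$, so $2\ell(K)$ divides $2^r-2a$. As $\ell(K)$ is a power of two less than $r$, it divides $a$. Thus the sum of $2a$ squares is hyperbolic over $K$.

If $q$ is isotropic over $F$, then $K/F$ is purely transcendental, and anisotropic forms stay anisotropic over $K$. Otherwise the Cassels--Pfister subform theorem shows that a nonzero anisotropic form which becomes hyperbolic over $K$ has dimension at least $r$. For both facts see \cite[Ch.~X, \S4]{Lam}. Since $2a<r$, the sum of $2a$ squares is already hyperbolic over $F$, and so $\ell(F)\mid a$.
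\end{proof}

\begin{proposition}\label{prop:no-more}
In Theorem~\ref{thm:asymptotic}, the second inequality of \eqref{eq:asymptotic} holds for all sufficiently small $c$.
\end{proposition}

\begin{proof}
Set at most seven $x$-variables equal to zero, so that their number $2m$ is divisible by $8$. Since $1/c\leqslant k\leqslant cr+1$, we have $2t\leqslant\binom{m-1}{k+1}$, and \eqref{eq:range} holds with $n_0=2^r$ and $k+1$ in place of $k$. Corollary~\ref{cor:lower} and Lemma~\ref{lem:expansion}(b) give
\[
 2^r-N_F(r,2^r-t)\leqslant\theta(F)\,\eta_{k+1}(1+24\eta_{k+1})\,t .
\]
For large $r$, the right-hand side is $\theta(F)(1+O(c))\,2kt/r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BeckLecouvey}
V.~Beck and C.~Lecouvey, \emph{Submodular functions in additive combinatorics problems for group actions and representations}, arXiv:2210.08845.

\bibitem{Chevalley}
C.~Chevalley, \emph{The Algebraic Theory of Spinors}, Columbia University Press, 1954.

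\bibitem{Flanders}
H.~Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

\bibitem{Harper}
L.~H. Harper, \emph{Optimal numberings and isoperimetric problems on graphs}, J. Combinatorial Theory \textbf{1} (1966), 385--393.

\bibitem{Hrubes}
P.~Hrube\v{s}, \emph{A subquadratic upper bound on sum-of-squares composition formulas}, 39th Computational Complexity Conference, 2024.

\bibitem{KP}
D.~Kazhdan and A.~Polishchuk, \emph{Almost invariant subspaces and operators}, arXiv:2107.08085.

\bibitem{Knorrer}
H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. \textbf{88} (1987), 153--164.

\bibitem{LamYiu}
K.~Y. Lam and P.~Yiu, \emph{Sums of squares formulae near the Hurwitz--Radon range}, Contemp. Math. \textbf{58}, Part II (1987), 51--56.

\bibitem{Lam}
T.~Y. Lam, \emph{Introduction to Quadratic Forms over Fields}, Graduate Studies in Mathematics 67, American Mathematical Society, 2005.

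\bibitem{LMO}
A.~Lenzhen, S.~Morier-Genoud and V.~Ovsienko, \emph{New solutions to the Hurwitz problem on square identities}, J. Pure Appl. Algebra \textbf{215} (2011), 2903--2911.

\bibitem{ShapiroBook}
D.~B. Shapiro, \emph{Compositions of Quadratic Forms}, de Gruyter Expositions in Mathematics 33, 2000.

\bibitem{Yuzvinsky}
S.~Yuzvinsky, \emph{A series of monomial pairings}, Linear and Multilinear Algebra \textbf{15} (1984), 109--119.

\bibitem{ZhangZhu}
C.~Zhang and H.~Zhu, \emph{The Hurwitz sum-of-squares problem depends on the base field}, arXiv:2605.00590.

\bibitem{JZhu}
J.~Zhu, \emph{On a conjecture of D.~B. Shapiro}, arXiv:2606.10391.

\bibitem{RingCSP}
\emph{A refutation of \#ETH via ring CSPs, and its algorithmic consequences}, arXiv:2612.34699.

\end{thebibliography}

\end{document}
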